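# Nonperturbative fixed point of a long-range $\mathcal{PT}$-symmetric $\phi^3$ quantum field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Perturbation theory predicts that the $\mathcal{PT}$-symmetric $ig\phi^3$ theory is trivial at its upper critical dimension and has a nontrivial infrared fixed point just below it. This paper proves the prediction for the weakly coupled lattice theory with kinetic term $|p|^\alpha$, where $\alpha=(d+\epsilon)/3$ and $1\le d\le5$. For small $\epsilon>0$ the complete renormalization-group flow converges to a fixed point that does not depend on the bare coupling or mass. The critical correlation functions have a non-Gaussian, Euclidean-invariant and scale-invariant limit, and the Yang-Lee edge exponent is exactly $(d-\alpha)/(d+\alpha)$. In four and five dimensions the limit is conformally invariant. At $\epsilon=0$ the theory is trivial, with logarithmic corrections.

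## I. Introduction

A Hamiltonian that commutes with $\mathcal{PT}$ can have real energies without being Hermitian [1]. The standard example is $H=p^2+ix^3$, whose spectrum is real and positive [2]. The corresponding Euclidean field theory,

$$\mathcal L=\tfrac12(\partial\phi)^2+\tfrac12m^2\phi^2+i\tfrac g6\phi^3+ih\phi, \tag{1}$$

also describes the Yang-Lee edge singularity [3].

Bender, Branchina and Messina [4] studied (1) at one loop. They found that it is trivial in $d=6$ and has a nontrivial fixed point in $d=6-\epsilon$, and they argued heuristically that it is stable. The renormalization-group (RG) functions are now known to six loops [5], and the functional RG has reached fourth order in derivatives [6]. All of these calculations are truncations, and none proves that the fixed point exists.

One obstacle is that there is no functional integral in $6-\epsilon$ dimensions. The usual remedy is to keep $d$ an integer and replace $p^2$ by $|p|^\alpha$ [7]. For the Hermitian $\phi^4$ theory this has led to a rigorous fixed point and to rigorous exponents [8], by methods that use the decay of $e^{-g\phi^4}$ at large fields. The weight $e^{-ig\phi^3/6}$ has no such decay. To our knowledge, the published work on the long-range $ig\phi^3$ theory is perturbative or numerical; see [9,10] for recent results.

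The purpose of this article is to construct that theory and its fixed point. Fix a radial Schwartz function $\rho\ge0$ whose Fourier transform satisfies $\hat\rho\ge0$ and $\hat\rho(0)=1$ and vanishes outside the unit ball. (Take the square of a function whose transform is a nonnegative bump.) With $R=e^t$, define on $\mathbb Z^d$

$$\dot J_t(x)=\alpha R^{-d-\alpha}\rho(x/R),\qquad J_t=\int_0^t\dot J_{t'}\,dt'. \tag{2}$$

Then $J_\infty(x)\sim c|x|^{-d-\alpha}$, and $1-\hat J_\infty(p)=c_\alpha|p|^\alpha+O(p^2)$ with $c_\alpha=\alpha\int_0^\infty u^{-\alpha-1}[1-\hat\rho(u)]\,du$. On a torus of odd side $N$, with $J_t$ periodized and $s=-h$, let

$$Z_t(s)=\int d\phi\,\exp\Big\{-\tfrac12\big(\phi,(1+m^2-J_t)\phi\big)-i\sum_x\Big(\tfrac g6\phi_x^3-s_x\phi_x\Big)\Big\}. \tag{3}$$

Let $U_n=-i^n\langle\phi_{x_1};\dots;\phi_{x_n}\rangle$ be the connected correlation functions, and let $\chi=\sum_xU_2(0,x)$. The infinite system is defined by letting $N\to\infty$ along a convergent subsequence and then $t\to\infty$. The dimensionless running coupling $g_t$ is defined in (12).

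**Theorem.** *Let $1\le d\le5$, $\alpha=(d+\epsilon)/3$ and $m^2\ge0$. For all sufficiently small $\epsilon\ge0$ and $g>0$ the following hold.*

*(a) There is a real $h_c$ such that the infinite-system $U_n$ exist and are analytic for $\operatorname{Re}h>h_c$. For $n\ge2$ they are nonnegative for $h>h_c$ and have finite limits $U_n^c$ as $h\downarrow h_c$.*

*(b) If $\epsilon>0$, the rescaled effective action and $g_t$ converge to a fixed point that is independent of $g$ and $m$. The error is $O(R^{-\epsilon+C\epsilon^2})$, and*

$$g_*^2/c_\alpha^3=\tfrac14(4\pi)^{d/2}\Gamma(d/2)\,\epsilon+O(\epsilon^2),\qquad \chi\asymp(h-h_c)^{-2\alpha/(d+\alpha)}. \tag{4}$$

*(c) If $\epsilon>0$, then for $n\ge2$ and $f_i\in C_c^\infty(\mathbb R^d)$ the limits*

$$\mathcal S_n(f_1,\dots,f_n)=\lim_{\ell\to\infty}\ell^{-n(d+\alpha)/2}\sum_xU_n^c(x_1,\dots,x_n)\prod_if_i(x_i/\ell) \tag{5}$$

*exist and are independent of $g$ and $m$. They are Euclidean invariant and scale covariant with dimension $\Delta=(d-\alpha)/2$. Moreover, $\mathcal S_3\neq0$ for some $f_i$ with disjoint supports. For $d=4,5$ the $\mathcal S_n$ satisfy the conformal Ward identities.*

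*(d) If $\epsilon=0$, then $g_t^2\sim1/(2b\log R)$, with $b$ given by (19). The sums in (5) are $O((\log\ell)^{1-n/2})$, and the sum with $n=2$ does not tend to zero. Also, $\chi\asymp(h-h_c)^{-1/2}|\log(h-h_c)|^{1/4}$.*

Several ingredients are borrowed. Using the interaction range as the RG parameter follows Hutchcroft's work on percolation [11]. The flow equation is that of Polchinski and of Brydges and Kennedy [12]. Identity (6) adapts the random-walk representation of [13] and resembles the Heilmann-Lieb path identity [14]. Stochastic characteristics for real flow equations appear in [15]. The passage from scale to conformal invariance follows the criterion of Delamotte, Tissier and Wschebor [16]. The new step is to use a hidden positivity of the $ig\phi^3$ theory in place of large-field estimates.

This positivity is established in Sec. II. Section III controls the running coupling, and Sec. IV proves convergence to the fixed point. Section V treats the critical behavior, Sec. VI proves conformal invariance, and Sec. VII contains concluding remarks.

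## II. Stability and flow equation for the $d$-dimensional $ig\phi^3$ theory

In this section and the next we work on a torus with $N\ge R$. We assume $\epsilon\le1/2$, so that $1/3\le\alpha\le11/6$. Constants depend only on $d$, $\rho$ and the indices shown, unless stated otherwise.

Put $\mu=R^{-\alpha}$. By Poisson summation, the transform of $\dot J_t$ is $\alpha\mu\hat\rho(Rp)$, so $j:=\sum_x\dot J_t(x)=\alpha\mu=-\dot\mu$. Thus $Q=1+m^2-J_t$ is positive definite. The function $Z_t$ is entire in $s$ and real for real $s$. With $P=-\log Z_t$, the $U_n$ are the derivatives of $P$. We write $M=U_1$ and $G=U_2$.

**Lemma 1.** *Let $s_*(t)$ be the smallest real zero of $Z_t$ on constant fields, and let $\bar s<s_*(t)$. If $\operatorname{Re}s_x\le\bar s$ for all $x$, then $Z_t(s)\ne0$ and*

$$|U_n(s)|\le U_n(\bar s)\quad(n\ge2),\qquad \operatorname{Re}M_x(s)\le M(\bar s).$$

*Proof.* We first show that $Z_t>0$ when all $s_x$ are sufficiently negative, uniformly in $t$. Fix a large $u_0$ and minimize $\frac12(u,Qu)+\sum(gu_x^3/6+s_xu_x)$ over $u_x\ge u_0$. The off-diagonal entries of $Q$ are nonpositive, so the minimizer is interior for sufficiently negative $s$. The shift $\phi\to\phi-iu$ then removes the linear term. It shows that $Z_t$ is a positive multiple of the mean of $e^{-ig\sum\phi^3/6}$ in a Gaussian measure with covariance at most $1/(gu_0)$. This mean is positive for large $u_0$.

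Next take two copies $\phi,\phi'$. At fixed $\phi+\phi'$, the field $(\phi-\phi')/\sqrt2$ is Gaussian with matrix $Q+ig(\phi+\phi')/2$. Hence $G$ is the mean of the inverse of this matrix. Expand the inverse in powers of $J_t$ and write each diagonal factor as a Laplace integral. This gives

$$G_{xy}(s)=\int\omega_{xy}(d\tau)\,\exp\{2P(s)-2P(s-g\tau/2)\}, \tag{6}$$

where $\omega_{xy}$ is a finite positive measure on vectors $\tau\ge0$.

A $k$th derivative of the exponent in (6), with $k\ge1$, is an integral of $U_{k+1}$ against a positive measure. So $U_2,\dots,U_{k+1}\ge0$ implies $U_{k+2}\ge0$. By induction, all derivatives of $G$ are nonnegative on the orthant where we know that $Z_t>0$.

By Bernstein's theorem [17], such a function is a Laplace transform, $G_{xy}(s)=\int e^{(s,n)}\nu_{xy}(dn)$, with $\nu_{xy}\ge0$ supported on $n\ge0$. The abscissa of convergence of a positive Laplace transform is a singular point [17], so the integral converges at $\bar s$. Therefore $P$ continues analytically to $\operatorname{Re}s\le\bar s$, and the first two claims follow.

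Finally, symmetry of $U_3$ gives $\nu_{xy}=n_y\pi_x$ away from $n=0$, with $\pi_x\ge0$. Hence

$$M_x(s)-M(\bar s)=\int\big(e^{(s,n)}-e^{(\bar s,n)}\big)\,d\pi_x+\sum_y\nu_{xy}(\{0\})(s_y-\bar s),$$

and the real part of this is nonpositive. ∎

From now on $s$ is constant unless it carries a spatial argument, and primes denote $\partial_s$. The moments $\psi_\nu=\sum_x|x|^\nu G_{0x}$, including $\chi=\psi_0$, have nonnegative derivatives of all orders. Taylor's theorem therefore gives

$$0\le\psi_\nu^{(k)}(s)\le k!\,\psi_\nu(\bar s)/(\bar s-s)^k\qquad(s<\bar s<s_*). \tag{7}$$

Differentiating (3) gives the exact flow equation

$$\partial_tP=\tfrac12\sum_{x,y}\dot J_t(x-y)\,(M_xM_y-G_{xy}). \tag{8}$$

We call the two terms the tree term and the loop term. Let $B=\sum_x\dot J_t(x)G_{0x}$. Then

$$0\le B^{(k)}\le CR^{-d-\alpha}\chi^{(k)}. \tag{9}$$

Let $\mathcal D=\partial_t-jM\partial_s$ be the derivative along the *characteristics* $\dot s=-jM$. Equation (8) gives

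$$\mathcal DM=-\tfrac12B',\qquad \mathcal D\chi=j\chi^2-\tfrac12B'',\qquad \mathcal DG\le G*\dot J_t*G. \tag{10}$$

If we use $M$ in place of $s$ as the variable and put $v=1/\chi$, then

$$\partial_ts=-jM+\tfrac12\partial_MB,\qquad\partial_tv=-j+\tfrac12\partial_M^2B. \tag{11}$$

## III. Renormalization-group analysis of the running coupling

Our renormalization condition is $\chi(t,s_t)=1/\mu$. Define

$$\bar M_t=M(t,s_t),\quad\lambda=\frac{\chi'}{\chi^3}\Big|_{s_t},\quad g_t=\lambda R^{\epsilon/2},\quad r=\frac{\mu^2}{\lambda},\quad y=\frac\lambda\mu(M-\bar M_t). \tag{12}$$

Here $\lambda$ is the cubic vertex at zero momentum, and $r$ is the natural unit of $s$. We call the region $|y|\le1/2$ the *window*.

**Proposition 2.** *For small $g$ and $\epsilon$, the point $s_t$ exists for all $t$, $g_t^2\le C(g^2+\epsilon)$, and the following hold.*

*(i) $s_t+0.45r<s_*$, and $\psi_\nu(t,s_t+0.45r)\le C_\nu R^\nu/\mu$ for all integers $\nu\ge0$.*

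*(ii) In the window, $\partial_Mv=-\lambda[1+O(g_t^2)]$. Along characteristics and at fixed $M$, $\dot y=[\alpha+O(g_t^2)]y+O(g_t^2)$.*

*(iii) $\dot{\bar M}_t=O(g_t^2\mu/\lambda)$, $\frac d{dt}(s_t-\mu\bar M_t)=O(g_t^2r)$, and*

$$\dot\lambda=-b_tg_t^2\lambda,\qquad\frac d{dt}\,g_t^{-2}=-\epsilon g_t^{-2}+2b_t,\qquad c\le b_t\le C. \tag{13}$$

*Proof.* At $t=0$, (3) is a product of Airy functions. Their differentiated asymptotic series gives $\chi=[2g(\theta-s)]^{-1/2}[1+O(g^2)]$, where $\theta=(1+m^2)^2/(2g)$ and $g(\theta-s)$ is of order one. Hence $\lambda=g[1+O(g^2)]$, and $v=1-y+O(g^2)$ for $|y|\le3/4$, together with all $y$-derivatives. The mass only shifts $s$ and $M$.

We now use a continuity argument. Suppose that, up to some time, $s_t$ exists, $g_t$ is below a small fixed constant, $s_t+0.45r<s_*$, and $\chi(t,s_t+0.45r)\le5/\mu$. We show that these inequalities then hold strictly.

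*Step 1: the window.* The function $\hat\chi(\sigma)=\mu\chi(s_t+r\sigma)$ is log-convex, with $\hat\chi(0)=\hat\chi'(0)=1$. Hence $\hat\chi\ge e^\sigma$. Since $y=\int_0^\sigma\hat\chi$, the window lies in $-\log2\le\sigma\le\log\frac32<0.41$, where $\frac12\le\hat\chi\le5$. In the window, (7) and (9) give

$$|\partial_M^kB|\le C_k\,g_t^2\mu\,(\lambda/\mu)^{k-2}. \tag{14}$$

By (11),

$$\dot{\bar M}_t=\frac{\partial_M^2B}{2\lambda},\qquad\frac d{dt}(s_t-\mu\bar M_t)=\tfrac12\partial_MB,\qquad\dot\lambda=-\tfrac12\partial_M^3B-\dot{\bar M}_t\,\partial_M^2v. \tag{15}$$

These give the first two bounds in (iii), $\dot\lambda=O(g_t^2\lambda)$, and the equation for $\dot y$. In particular, characteristics and lines of constant $M$ stay in the window when followed backward in time.

Now integrate $\partial_t\partial_M^kv=\frac12\partial_M^{k+2}B$ from time $0$, for $k=2,3$. The bound (14) grows exponentially in $t$, so the upper limit dominates:

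$$|\partial_M^kv|\le Cg_t^2\mu\,(\lambda/\mu)^k\qquad(k=2,3). \tag{16}$$

This proves (ii) and gives $v=\mu[1-y+O(g_t^2)]$.

*Step 2: moments.* The cross terms in the second moment of $G*\dot J_t*G$ vanish by reflection symmetry. So (10) gives $\mathcal D\psi_2\le2j\chi\psi_2+CR^2\mu\chi^2$. In the window $B''\le Cg_t^2\chi$, and therefore

$$\mathcal D(\psi_2/\chi^2)\le CR^2\mu+Cg_t^2\,\psi_2/\chi^2 .$$

Since $R^2\mu=R^{2-\alpha}$ grows at rate at least $1/6$, we get $\psi_2\le CR^2/\mu$. The Schwarz inequality bounds $\psi_1$. For $\nu\ge3$ the cross terms contain only lower moments, and the same argument gives $\psi_\nu\le C_\nu R^\nu/\mu$ by induction.

*Step 3: beyond the window.* Let $t'=\max(0,t-\alpha^{-1}\log2)$. Follow forward the two characteristics that start at time $t'$ from $y=0$ and from $y=3\mu_t/(4\mu_{t'})$. The second starting point is in the window, or else $t'=0$ and the Airy estimate applies. The first characteristic ends at $y=O(g_t^2)$.

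On the second characteristic $\mathcal Dv\ge-j$, so $v\ge\mu_t[\frac14-O(g_t^2)]$. It cannot reach $s_*$, because $\chi$ increases with $s$ and diverges at a zero of $Z_t$.

Since $B'$ increases with $s$, (10) shows that the difference in $M$ between two characteristics cannot grow. Their final separation in $s$ is therefore at least

$$\int\big[v(t',M)-(\mu_{t'}-\mu_t)\big]\,dM, \tag{17}$$

where the integral runs between their initial values of $M$. Here (17) equals $r\,[\int_0^{3/4}(1-y)\,dy+O(g_t^2)]=r\,[\frac{15}{32}+O(g_t^2)]$. Hence $\chi(t,s_t+0.46r)\le4.1/\mu$, which improves the hypothesis. Integrating the inequalities for $\mathcal D\psi_\nu$ along the second characteristic, over this bounded time, proves (i).

*Step 4: the beta function.* At fixed $M$, (8) gives $\partial_t\hat G(p)=\alpha\mu\hat\rho(Rp)\hat G(p)^2+E(p)$. Here $E$ is the transform of the even kernel

$$\tfrac12(\partial_MB)\,G'_{0x}-\tfrac12\sum_{z,w}\dot J_t(z-w)\,U_4(0,x,z,w).$$

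By (i) and (7), in the window, $|\partial_M^k[E(p)-E(0)]|\le C_kg_t^2\mu^{-1}(\lambda/\mu)^k(R|p|)^2$. The same bound without the factor $g_t^2$ holds for $\chi-\hat G(p)$.

Write $1/\hat G(p)=v+\omega_t(p)+\Sigma(p)$, where $\omega_t(p)=\hat J_t(0)-\hat J_t(p)\in[0,C\mu R^2p^2]$. Then $\Sigma=0$ at $t=0$, and

$$\partial_t\Sigma=E(0)/\chi^2-E(p)/\hat G(p)^2 .$$

For $R|p|\le1$ we have $\hat G\asymp1/\mu$ as long as $|\Sigma|\le\mu/4$. Integration then gives $|\partial_M^k\Sigma|\le Cg_t^2\mu(\lambda/\mu)^k$ for $k\le3$, because the integrand grows exponentially. So the condition on $\Sigma$ persists.

Together with (16), this gives $\partial_M^3\hat G=6\lambda^3(\mu+\omega_t)^{-4}+O(g_t^2\lambda^3/\mu^4)$ at $\bar M_t$. Substituting in (15) yields (13), with

$$b_t=3\alpha\mu R^{-\epsilon}N^{-d}\sum_p\frac{\hat\rho(Rp)}{[\mu+\omega_t(p)]^4}+O(g_t^2). \tag{18}$$

This lies between two positive constants. Then (13) gives $g_t^2\le C(g^2+\epsilon)$, which closes the continuity argument. ∎

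The bounds are uniform in $N$, and the moment bounds make $M_0$ depend arbitrarily weakly on distant values of $s$. By the Arzelà-Ascoli theorem, a subsequence converges with all derivatives as $N\to\infty$. We work with such a limit from now on. It satisfies the inequalities of Lemma 1, the derivatives of (8), and Proposition 2.

To evaluate (18), note that $\mu+\omega_t(p)=\mu[A(Rp)+O(R^{\alpha-2})]$, where

$$A(q)=1+\alpha\int_0^1u^{-\alpha-1}[1-\hat\rho(uq)]\,du .$$

We have $(\alpha-q\cdot\nabla)A=\alpha\hat\rho$, and $A=c_\alpha$ on $|q|=1$. Hence $3\alpha\hat\rho A^{-4}=\nabla\cdot(qA^{-3})+\epsilon A^{-3}$. It follows that $b_t=b+O(g_t^2+R^{\alpha-2})$, where

$$b=3\alpha\int\frac{d^dq}{(2\pi)^d}\frac{\hat\rho}{A^4}=\frac{2}{(4\pi)^{d/2}\Gamma(d/2)\,c_\alpha^3}+O(\epsilon). \tag{19}$$

For $\epsilon=0$, (13) now gives $g_t^{-2}=2bt+O(\log t)$. For $\epsilon>0$ it gives $g_t^2=\epsilon/(2b)+O(\epsilon^2)$ for all large $t$.

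## IV. RG analysis of the complete effective action

We now prove that the whole effective action converges when $\epsilon>0$. Let $\langle x\rangle=1+|x|$ and $(T_y\sigma)(x)=\sigma(x+y)$. Let $X$ be the space of complex $C^2$ functions on $\mathbb R^d$ with norm

$$\|\sigma\|=\sup_x\max_{k\le2}|\nabla^k\sigma(x)|/\langle x\rangle^2 .$$

We describe the effective action by its rescaled gradient

$$\Phi_t(\sigma)=(\lambda/\mu)\big[M_0\big(t,s_t+r\sigma(\cdot/R)\big)-\bar M_t\big].$$

This functional is invariant under $x\to-x$, and it satisfies $\Phi_t(0)=0$ and $D\Phi_t(0)[1]=D^2\Phi_t(0)[1,1]=1$. For $\operatorname{Re}\sigma\le0.44$, Lemma 1 and Proposition 2 show that each $D^k\Phi_t(\sigma)$ is dominated by a positive measure whose moments are bounded uniformly in $t$.

For functionals we use the norms

$$\|w\|_\beta=\sup_{\operatorname{Re}\sigma\le\beta}\frac{|w(\sigma)|+\|Dw(\sigma)\|}{(1+\|\sigma\|)^6}.$$

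Every functional below is analytic along bounded directions, and its derivatives are bounded on $X$ by polynomials in $\|\sigma\|$. We may therefore use Cauchy's estimate and Itô's formula.

### A. One RG step

Fix a large $L$ and put $\tau=\log L$. Keeping the units of time $t$, define

$$F(u,\sigma)=(\lambda/\mu)\big[M_0\big(t+u,\;s_t-(\mu_t-\mu_{t+u})\bar M_t+r\sigma(\cdot/R)\big)-\bar M_t\big].$$

Put $K_u(x)=\alpha e^{-(d+\alpha)u}\rho(e^{-u}x)$ and $(K*F)(x)=\int K_u(x-z)F(u,T_z\sigma)\,dz$. Then (8) becomes

$$\partial_uF=DF[K*F]-\tfrac12g_t^2\operatorname{Tr}(K_uD^2F)+e. \tag{20}$$

Here $e$ is the error made by replacing a Riemann sum of mesh $1/R$ by an integral. For $u\le\tau$ it obeys $|e|+\|De\|\le C_LR^{-1}(1+\|\sigma\|)$.

Take two such solutions $F^1,F^2$. They may have different bare couplings, different starting times $t_i$, and rotated lattices. Their difference solves the linear equation

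$$\partial_uw=Dw[K*F^1]-\tfrac12g_{t_1}^2\operatorname{Tr}(K_uD^2w)+DF^2[K*w]+f, \tag{21}$$

where the norm of $f$ is at most $C_L(|g_{t_1}^2-g_{t_2}^2|+e^{-t_1}+e^{-t_2})$.

Call $w$ *normalized* if $w(0)=0$, $Dw(0)$ annihilates affine functions, and $D^2w(0)[1,1]=0$. The difference $F^1-F^2$ is normalized at $u=0$. Normalized functionals are small on slowly varying fields, as measured by

$$\|S\|_L=\max_{k\le2}\max\Big\{\sup_{|x|\le2L}L^k|\nabla^kS|,\ \sup_{|x|\ge L}L^2|\nabla^kS|/\langle x\rangle^2\Big\}.$$

**Lemma 3.** *If $w$ is normalized and $\operatorname{Re}S\le1/8$, then*

$$|Dw(S)[k]|\le C\|w\|_{1/4}\big\{\|k\|_L\,(L^{-2}+\|S\|_L^2)+\|k\|\,\|S\|^6\big\},$$

$$|w(S)|\le C\|w\|_{1/4}\big\{\|S\|_L\,(L^{-2}+\|S\|_L^2)+\|S\|^6\big\}.$$

*Proof.* Take $\|w\|_{1/4}=1$. Since $\|k\|\le C\|k\|_L$, both bounds are immediate unless $\|S\|_L$ is below a small constant. Assume that it is, and take $\|k\|_L=1$.

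Let $\vartheta$ be a smooth cutoff equal to $1$ for $|x|\le L$ and $0$ for $|x|\ge2L$. Then $\vartheta k$ is bounded in $C^2$, and

$$\|k-\vartheta k\|+\|\vartheta k-k(0)-x\cdot\nabla k(0)\|\le CL^{-2},\qquad\|\vartheta k-k(0)\|\le CL^{-1}.$$

The same bounds hold for $S$, with a factor $\|S\|_L$.

Replacing $k$ by $\vartheta k$ costs $O(L^{-2})$. Replacing $S$ by $\vartheta S$ also costs $O(L^{-2})$, by Cauchy's estimate in the direction $\vartheta k$. Cauchy's estimate in the direction $\vartheta S$ then gives

$$Dw(\vartheta S)[\vartheta k]=Dw(0)[\vartheta k]+D^2w(0)[\vartheta S,\vartheta k]+O(\|S\|_L^2).$$

By normalization, the first term is $O(L^{-2})$ and the second is $O(L^{-1}\|S\|_L)$. This proves the first bound. Integrating it from $0$ to $S$ proves the second. ∎

Write $\sigma_L=L^{-2\alpha}\sigma(\cdot/L)$ and $\tilde w(\sigma)=L^\alpha w(\tau,\sigma_L)$. Let $\delta$ bound $g_{t_i}$ and $e^{-t_i}$.

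**Proposition 4.** *Let $L$ be large, and let $\delta$ be small depending on $L$. If $w$ solves (21) and is normalized at $u=0$, then*

$$\|\tilde w\|_{1/3}\le(CL^{-1/6}+C_L\delta)\,\|w(0,\cdot)\|_{1/4}+C_L\sup_u\|f\|. \tag{22}$$

*Proof.* *Representation.* Let $W_u$ be a real Gaussian process with independent increments and covariance $K_u(x-z)\,du$. It exists and is smooth in $x$, because $\hat\rho\ge0$. Solve, backward from $u=\tau$,

$$S_u=\sigma_L+\int_u^\tau(K*F^1)(u',S_{u'})\,du'+ig_{t_1}(W_\tau-W_u). \tag{23}$$

Let $\bar\sigma_u$ be the real constant characteristic of $F^1$ that ends at $L^{-2\alpha}/3$. It ends at $y=1-3^{-1/2}+O(C_L\delta)<0.43$, so it stays in the window, and $\bar\sigma_0\le1/8$.

The noise in (23) is imaginary. The last inequality of Lemma 1 therefore shows that Picard iteration preserves $\operatorname{Re}S_u\le\bar\sigma_u$. The drift is Lipschitz on this set, so (23) has a solution. The norm of $f$ in (22) is taken over this set.

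Let $\mathcal G_u$ be the random operator $(\mathcal G_uY)(x)=DF^2(u,T_xS_u)[T_x(K_u*Y)]$. Define measures $\mathcal A_u$ by $\mathcal A_\tau=\delta_0$ and $\partial_u\mathcal A_u=-\mathcal A_u\mathcal G_u$. Itô's formula applied to $\int\mathcal A_u(dz)\,w(u,T_zS_u)$ gives

$$w(\tau,\sigma_L)=\mathbb E\int\mathcal A_0(dz)\,w(0,T_zS_0)+\mathbb E\int_0^\tau du\int\mathcal A_u(dz)\,f(u,T_zS_u). \tag{24}$$

*Deterministic bounds.* Write $\langle x\rangle_L=\langle x/L\rangle$, and let $D$ now denote the derivative in $\sigma$. On $\operatorname{Re}S\le\bar\sigma_u$, the kernel $D^kF^i(u)$ is dominated by a fixed positive measure of mass at most $C_ke^{(2k-1)\alpha u}$, with moments on the scale $e^u$.

By Proposition 2(ii), the product of the masses of $K_u$ and $DF^i$ is at most $\alpha+Ce^{\alpha(u-\tau)}+C_L\delta$. Inserting the weight $\langle x\rangle_L^\nu$ costs a further factor $1+C_\nu e^u/L$. Gronwall's inequality gives

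$$\int|\mathcal A_u|(dz)\,\langle z\rangle_L^\nu\le C_\nu L^\alpha e^{-\alpha u},\qquad|DS_u[k](x)|\le CL^{-\alpha}e^{-\alpha u}\langle x\rangle_L^2\|k\|. \tag{25}$$

The second bound also holds for two $x$-derivatives of $DS_0[k]$, since these can be placed on $K_u$.

The operator $D\mathcal G_u[k]$ has size $e^{-\alpha u}\cdot e^{3\alpha u}\cdot L^{-\alpha}e^{-\alpha u}\|k\|$, whose integral over $[0,\tau]$ is $O(\|k\|)$. So $D\mathcal A_0[k]$ obeys the same bound as $\mathcal A_0$, times $\|k\|$. Both are dominated by deterministic measures.

*Slowness of $S_0$.* By (20) and Itô's formula, $F^1(u,T_xS_u)-F^1(\tau,T_x\sigma_L)$ is a stochastic integral with prefactor $g_{t_1}$, plus an integral of $e$. Hence

$$S_0=\sigma_L+\Big(\int_0^\tau K_u\,du\Big)*F^1(\tau,\sigma_L)+\mathcal E. \tag{26}$$

Put $\varsigma=1+\|\sigma\|$. The Burkholder and Sobolev inequalities, applied on unit cubes, show that $\|\mathcal E\|\le C_L\delta\varsigma$ in every $L^p$. They also bound $D\mathcal E[k]$ and two of its $x$-derivatives on $|x-z|\le2L$ by $C_L\delta\varsigma\langle z\rangle^C\|k\|$ in every $L^p$.

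In the main term of (26), $L^\alpha F^1(\tau,T_x\sigma_L)$ is a function of $T_{x/L}\sigma$ whose derivatives are bounded independently of $L$. If $x$-derivatives are placed on $K_u$, the main term is bounded by $CL^{-\alpha}\varsigma\langle x\rangle_L^2$. If they are placed on $F^1$, each gains a factor $1/L$, and the bound is at most quadratic in $\varsigma$.

We use the second choice in the inner region of $\|\cdot\|_L$. In the outer region we use the first choice and (25). With $\eta=CL^{-\alpha}+C_L\delta$, we obtain in every $L^p$, up to powers of $\langle z\rangle_L$,

$$\|T_zS_0\|\le\eta\varsigma,\qquad\|T_zS_0\|_L\le\eta\varsigma^2,$$

$$\|T_zDS_0[k]\|\le\eta\|k\|,\qquad\|T_zDS_0[k]\|_L\le\eta\varsigma^2\|k\|.$$

Insert these bounds, (25) and Lemma 3 into (24) and into its derivative. The first term contributes at most

$$CL^{2\alpha}\big[\eta(L^{-2}+\eta^2)+\eta^6\big]\,\varsigma^6\,\|w(0,\cdot)\|_{1/4}$$

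to $|\tilde w|+\|D\tilde w\|$. Since $L^{\alpha-2}+L^{-\alpha}\le2L^{-1/6}$, this gives the first term in (22). The second term of (24) gives the other. ∎

### B. Convergence

With $\tilde F(\sigma)=L^\alpha F(\tau,\sigma_L)$, we have

$$\Phi_{t+\tau}(\sigma)=c\,\big[\tilde F(\sigma_0+\sigma/c)-\tilde F(\sigma_0)\big].$$

The constants $\sigma_0=O(C_L\delta)$ and $c=1+O(C_L\delta)$ are fixed by $D\tilde F(\sigma_0)[1]=1$ and $c=D^2\tilde F(\sigma_0)[1,1]$. For two solutions they differ by $O(\|\tilde w\|_{1/3})$, by Cauchy's estimate. So the new difference has norm at most $C\|\tilde w\|_{1/3}$, with $C$ independent of $L$.

Compare one flow at time $t$ with another at time $t+t'$, where $0\le t'\le1$. Let $\mathcal W(t)$ be the $\|\cdot\|_{1/4}$ distance between the two $\Phi$'s, and let $\zeta(t)$ be the difference of the two values of $g_t^{-2}$. Choose $L$ large and then $g,\epsilon$ small. For large $t$ both couplings satisfy $g_t^2\le C\epsilon$, so (22) gives

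$$\mathcal W(t+\tau)\le\tfrac12\mathcal W(t)+C\epsilon^2|\zeta(t)|+Ce^{-t}.$$

By (15) and the identity $B=\alpha R^{-d}D\Phi_t[\rho]$, the coefficient $b_t$ is a polynomial in finitely many derivatives of $\Phi_t$ at $0$, in the directions $1$ and $\rho$. Hence (13) gives $\dot\zeta=-\epsilon\zeta+O(\mathcal W)$.

Put $\omega=\epsilon-C_1\epsilon^2$. Let $\bar{\mathcal W}$ and $\bar\zeta$ be the suprema of $e^{\omega t}\mathcal W$ and $e^{\omega t}|\zeta|$ over a late time interval. Then

$$\bar{\mathcal W}\le C'+\tfrac34\bar{\mathcal W}+C\epsilon^2\bar\zeta,\qquad\bar\zeta\le C'+\frac{C\bar{\mathcal W}}{C_1\epsilon^2},$$

where $C'$ does not depend on the length of the interval. For large $C_1$ both suprema are therefore bounded.

Comparing a flow with itself shows that $(\Phi_t,g_t)\to(\Phi_*,g_*)$ with error $O(e^{-\omega t})$. Comparing different flows shows that the limit is independent of $g$, $m$ and the subsequence in $N$. Comparing a flow with its rotation shows that $\Phi_*$ is $O(d)$ invariant. Equations (13) and (19) give the value of $g_*$ in (4).

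## V. Critical behavior and scaling limit

### A. Equation of state

By Proposition 2(iii), $s_t$ converges to a limit $s_c=-h_c$, and $s_c=s_t-\mu\bar M_t+O(g_t^2r)$.

Follow to infinite time the characteristics that start at time $t$ from $y=-1/4$ and $y=-1/2$. Both remain in $y<0$. On the first, $\mathcal Dv\ge-j$ gives $\chi\le5/\mu_t$. By (17), their separation is always at least $r_t\,[\frac3{32}-O(g_t^2)]$. So (7) gives $\chi^{(k)}\le C_k/(\mu_tr_t^k)$ on the second.

By (9) and (10), on the second characteristic $M$ changes by $O(g_t^2\mu_t/\lambda_t)$ and $v$ changes by $-\mu_t[1+O(g_t^2)]$. At its endpoint, therefore,

$$h-h_c=\big[\tfrac18+O(g_t^2)\big]\,\frac{R^{-(d+\alpha)/2}}{g_t},\qquad\chi=\big[2+O(g_t^2)\big]R^\alpha. \tag{27}$$

The endpoint depends continuously on $t$, so these endpoints cover an interval above $h_c$. Inserting $g_t\asymp1$ or $g_t\asymp t^{-1/2}$ proves the statements about $\chi$ in (b) and (d).

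### B. Correlation functions

Fix $f\ge0$ in $C_c^\infty$, and put $t=\log\ell$. At time $t+u$ define

$$V_{n,k}=g_t^2\,r_t^{\,n+k}\,\partial_s^k\sum_xU_n(x_1,\dots,x_n)\prod_if(x_i/\ell).$$

The sum in (5), with its prefactor, equals $g_t^{n-2}V_{n,0}$. By positivity, bounds for one $f$ also control products of different test functions.

Differentiate (8). For $k\ge1$ we may drop the loop term, which is negative. In the tree term the legs split into two groups. Either one group has only constant legs, or both contain test functions. Since $\lambda$ decreases, in the window we get

$$\mathcal DV_{n,k}\le kj\chi V_{n,k}+C\sum_{1\le l<k}e^{2\alpha(k-l)u}V_{n,l}+Ce^{-(d+\alpha)u}\sum V_{n_1,k_1+1}V_{n_2,k_2+1}.$$

The last sum runs over $n_1+n_2=n$ and $k_1+k_2=k$, with $n_i\ge1$.

Along a characteristic in the window, (10) shows that $\int j\chi$ over an interval of length $u$ is at most $(\alpha+C\sup g_t^2)u+C$. Put $\gamma=\alpha/20$ and recall that $d+\alpha=4\alpha-\epsilon$. Induction on $n$, and then on $k$, gives

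$$V_{n,k}\le C_{n,k,f}\,e^{[(2k-1)\alpha+\gamma]u}\qquad(k\ge1). \tag{28}$$

The smallness required of $g$ and $\epsilon$ does not depend on $n$ or $k$. By monotonicity in $s$, (28) also holds to the left of the window.

For $k=0$ and $n\ge2$, the tree and loop terms are now both $O(e^{-\alpha u/2})$. The loop term carries an extra factor $g_t^2$. By (28), the variation of $V_{n,0}$ across the window is also $O(e^{-\alpha u/2})$.

It follows that $V_{n,0}$ converges along each characteristic of Sec. V A. Lemma 1 and Vitali's theorem extend this convergence to $\operatorname{Re}h>h_c$. As $h\downarrow h_c$, these characteristics stay in the window for an arbitrarily long time. So the critical limit $V_{n,0}^c$ exists, and

$$V_{n,0}^c=V_{n,0}(u,s_{t+u})+O(e^{-\alpha u/2}) \tag{29}$$

uniformly in $\ell$. This proves (a). It also proves the upper bounds in (d), since $g_t^2\asymp1/\log\ell$ when $\epsilon=0$.

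Now let $\epsilon>0$. For fixed $u$, the first term on the right of (29) is a Riemann sum of derivatives of $\Phi_{t+u}$ in bounded directions. Its prefactor is determined by $g_{t+u}/g_t$. By Sec. IV it converges as $\ell\to\infty$, to a Euclidean-invariant limit independent of $g$ and $m$. Letting $u\to\infty$ proves that (5) exists and has these properties. Scale covariance follows from the existence of the limit.

It remains to show that the limit is interacting. In the window, consider the positive measure $U_3(0,\cdot,\cdot)$ in the units of $\Phi_t$. It has mass of order one and bounded moments.

Apply (28) with $(n,k)=(2,1)$, starting from time $t-u$. In the units of that earlier time, the total mass of $U_3$ is at least $ce^{(3\alpha-\gamma)u}$. Hence the fraction of the mass within distance $e^{-u}$ of a diagonal is $O(e^{-\alpha u})$.

A partition of unity therefore gives a finite family of triples of nonnegative test functions, with disjoint supports in each triple, for which $\sum V_{3,0}\ge c$ at $u=0$. The family and $c$ do not depend on $g$ or $\epsilon$.

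Along a characteristic the tree term is nonnegative, and the loop term removes only $O(g_t^2)$. So $\sum V_{3,0}^c\ge c/2$, and $\mathcal S_3>0$ for one of the triples. The same comparison gives $V_{2,0}^c\ge c$ when $f=1$ on a large ball, for all small $\epsilon\geq0$. This completes (d).

## VI. Conformal invariance in four and five dimensions

Letting $t\to\infty$ in (20) gives a solution $F$ for all $u\ge0$, with coupling $g_*$ and $e=0$. The equation is unchanged by the substitution

$$F(u,\sigma)\to F(u,\sigma+c_1+c_2e^{-\alpha u})-c_2 .$$

By (15), the reference values $\bar M_t$ and $s_t-\mu\bar M_t$ move at constant speed in the units $\mu/\lambda$ and $r$. We can therefore choose $c_1,c_2$ so that the reference field is $\sigma_u=\sigma_0e^{-(d-\Delta)u}$ and

$$F(u,\sigma)=e^{-\Delta u}F\big(0,\;e^{(d-\Delta)u}\sigma(e^u\,\cdot)\big). \tag{30}$$

Let $\xi$ be a conformal Killing field. Put $\kappa=\nabla\cdot\xi/d$, $\mathcal L_a=\xi\cdot\nabla+a\kappa$ and $F_x(\sigma)=F(T_x\sigma)$. Let $K^\kappa(x,z)=\frac12[\kappa(x)+\kappa(z)]K_u(x-z)$, and define

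$$o_x(\sigma)=DF_x[\mathcal L_{d-\Delta}\sigma]-(\mathcal L_\Delta F)(x)-DF_x[K^\kappa F]+\tfrac12g_*^2\operatorname{Tr}(K^\kappa D^2F_x). \tag{31}$$

This vanishes for translations and rotations. By (30) it also vanishes for dilations.

Now take $\xi=2(n\cdot x)x-|x|^2n$, with $n$ a fixed vector. Translating $\xi$ changes it only by fields for which (31) vanishes. Hence $o_x(\sigma)=o(T_x\sigma)$, where $o=o_0$.

The functional $o$ solves (21) with $F^1=F^2=F$ and $f=0$. To see this, write the flow as $\partial_uZ=-\frac12g_*^2(\partial,K_u\partial)Z$, where $\partial=\delta/\delta\sigma$ and $F=-g_*^2\,\partial\log Z$. Then (31) is the change in $F$ generated by the operator

$$(\mathcal L_{d-\Delta}\sigma,\partial)+\tfrac12g_*^2(\partial,K^\kappa\partial).$$

This operator commutes with the flow, because $K_u$ is radial and so

$$(\mathcal L^{x}_{d-\Delta}+\mathcal L^{z}_{d-\Delta})K_u(x-z)=-\partial_uK^\kappa(x,z).$$

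Written in terms of $F$, the commutation is an identity between absolutely convergent integrals of its derivatives. It does not require $Z$ to exist in infinite volume.

The functional $o$ is odd under $x\to-x$, so it vanishes on constant fields. At a constant field, the kernel of $Do$ is translation invariant and odd. It is also symmetric, because $o$ is a gradient, and so it vanishes. Thus $o$ is normalized about $\sigma_0$. Its norm is finite by the moment bounds.

Because $\xi$ is quadratic, $o$ obeys (30) with an extra factor $e^u$. In the units of Sec. IV A this gives $L\|o\|_{1/4}\le C\|\tilde o\|_{1/3}$. Proposition 4 gives $\|\tilde o\|_{1/3}\le\|o\|_{1/4}$. For large $L$ these two inequalities force $o=0$.

Differentiate the identity $o_x=0$ at $\sigma_u$ in the directions $f_2,\dots,f_n$, and integrate it against $f_1(x)$. By (29), as $u\to\infty$ the terms in which $\mathcal L$ acts on a test function tend to

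$$g_*^{2-n}\sum_i\mathcal S_n(f_1,\dots,\mathcal L_{d-\Delta}f_i,\dots,f_n). \tag{32}$$

There are three other kinds of terms:

- $e^{-(d-\Delta)u}$ times $V_{n,1}$;
- $e^{-(d+\alpha)u}$ times $V_{n_1,1}V_{n_2,1}$;
- $e^{-(d+\alpha)u}$ times $V_{n,2}$.

In each, one of the summed legs carries an extra weight $O(|x|)$. Hölder's inequality, applied between (28) and a high moment from Proposition 2(i), shows that this weight costs at most $e^{(1+\gamma)u}$. All of these terms are therefore $O(e^{(1-\alpha+2\gamma+\epsilon)u})$.

For $d\ge4$ we have $\alpha-2\gamma\ge6/5$, so they tend to zero. Hence (32) vanishes. This is the special conformal Ward identity, and the proof of the Theorem is complete. ∎

## VII. Conclusions

For the long-range $ig\phi^3$ theory, the RG picture proposed in [4] holds beyond perturbation theory. The partition function stays positive down to the Yang-Lee edge. The theory is trivial at the upper critical dimension. Just below that dimension it flows to an interacting fixed point, which for $d=4,5$ is a nonlocal conformal field theory.

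As a check, setting $d=6$ in (4) gives $32\pi^3\epsilon$. This is the fixed point of the beta function of [4] when its wave-function term is omitted, as is appropriate for $\alpha<2$.

The exponents are exact. The field dimension is $\Delta=(d-\alpha)/2$, and (27) gives the edge exponent $(d-\alpha)/(d+\alpha)$. The double expansion about $d=6$, $\alpha=2$ in [10] produces a correction of order $\epsilon^2$ to $\Delta$. The Theorem shows that no such correction occurs in integer dimensions $d\le5$ at small $\epsilon$ and weak coupling.

The proof does not cover the local theory $\alpha=2$, since Steps 2 and 4 of Proposition 2 and the bound (22) all use $\alpha<2$. It also leaves open large bare coupling, independence of the limit from $\rho$, conformal invariance for $d\le3$, and the reality of the excited spectrum.
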